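\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathbf m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}
\title{Sharp Wehrl Entropy Bounds for $SU(r,n)$, $Sp(n,\R)$ and
Other Hermitian Groups of Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the coherent states, and no other states, minimize the
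Wehrl entropy in every scalar holomorphic discrete series
representation of $SU(r,n)$, of $Sp(n,\R)$ and of the metaplectic
group. We prove the same on every irreducible bounded symmetric
domain, the exceptional ones included, for every real weight that is
at least $7/6$ times the genus. Earlier proofs for noncompact simple
groups were confined to rank one. The first result comes from a sharp
logarithmic Sobolev inequality on the Shilov boundary of a larger
domain, and is accompanied by sharp norm estimates with non-integer
exponents. The second comes from a commutator estimate, which shows
that the entropy is unstable at every non-coherent critical point.
\end{abstract}

\section{Introduction}

The entropy $-\int\rho\ln\rho$ of a probability density $\rho$ on a
phase space is small when $\rho$ is concentrated. A classical density
can be concentrated as sharply as one likes. This is no longer so for
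a density that comes from a quantum state $f$ through the coherent
state transform, $\rho_f(z)=|\langle f,e_z\rangle|^2$, where $e_z$ is
the coherent state at the point $z$. The entropy $S(f)$ of $\rho_f$ is
called the \emph{Wehrl entropy} of $f$, and one expects it to be least
when $f$ is itself coherent.

For the Heisenberg group this was conjectured by Wehrl [Weh] and
proved by Lieb [Lie], and Carlen [Car] found the cases of equality.
Lieb and Solovej proved it for $SU(2)$ and for the symmetric
representations of $SU(N)$ [LS1, LS2]. H.~Zhang [Zha] has recently
proved it for all compact connected semisimple groups.

For noncompact simple groups the natural setting is the holomorphic
discrete series. Bandyopadhyay [Ban] considered the representation of
$SU(1,1)$ with quantum number $k$ and conjectured that
$S(f)\ge 2k/(2k-1)$. From a sharp estimate for the $L^{2+1/k}$ norm of
the transform she deduced
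\[
S(f)\ge 2k\ln\Big(1+\frac1{2k-1}\Big).
\]
After further work by Lieb and Solovej [LS3], the conjecture was
proved by Kulikov [Kul], for all convex functionals, by means of the
isoperimetric inequality in the hyperbolic plane; see also [Fra].
Singh [Sin] reduced the case of $SU(1,n)$ to the isoperimetric problem
in complex hyperbolic space, and a solution of that problem is given
in a preprint of Kalaj [Kal].

These proofs use the fact that the superlevel sets of a coherent
density are geodesic balls, which is special to rank one. The proof in
[Zha] does not carry over either, because it adds up second variations
along a Casimir operator, and for a noncompact group the terms have
both signs. In higher rank, van Haastrecht and G.~Zhang [HZ] obtained
the sharp bound on $\int\rho_f^{\,p}$ for \emph{integers} $p$. This
does not determine the minimum of the entropy, which is a derivative
at $p=1$. As far as we know, that minimum has not been found for any
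holomorphic discrete series of a simple group of rank two or more.

In this paper we find it in every rank. Let $D=G/K$ be an irreducible
bounded symmetric domain of dimension $d$, rank $r$ and genus $g$. The
scalar holomorphic discrete series of the universal cover of $G$ is
labeled by a real weight $\nu>g-1$; for $SU(1,1)$ one has $g=2$ and
$\nu=2k$. Our main result, Theorem \ref{main}, is that \emph{the Wehrl
entropy is minimized exactly by the coherent states} in each of the
following cases:
\begin{enumerate}
\item[(A)] $G=SU(r,n)$ and $\nu\in\Z$; or $G=Sp(n,\R)$ and
$\nu\in\frac12\Z$; or $G=SO^*(2n)$ and $\nu$ is an odd integer;
\item[(B)] $G$ is arbitrary and $\nu$ is any real number with
$\nu\ge g+\frac13(g-d/r)$. This includes all $\nu\ge\frac76g$.
\end{enumerate}
Case (A) contains the entire scalar holomorphic discrete series of
$SU(r,n)$, of $Sp(n,\R)$ and of the metaplectic group. For $SU(r,n)$
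the inequality reads
\[
S(f)\ \ge\ \sum_{i=1}^{r}\sum_{j=1}^{n}\frac{\nu}{\nu-i-j+1},
\qquad \nu=r+n,\ r+n+1,\dots
\]
For $r=n=1$ this is the bound conjectured in [Ban]. For these groups
we also obtain the sharp bound on $\int\rho_f^{\,p}$ for a range of
non-integer $p$ (Corollary \ref{norm}). For integer $\nu$ the range
contains $p=1+1/\nu$, which corresponds to the exponent $2+1/k$ above.

Our results do not cover every weight. Those in the interval
$g-1<\nu<g+\frac13(g-d/r)$ that are not listed in (A) are left open in
rank $r\ge2$. We do not treat vector-valued representations or general
convex functionals.

No isoperimetric inequality is used. We start from the method of Frank
and Lieb [FL]: move an optimizer so that its center of mass is at the
origin, and test the second variation with the coordinate functions.
Second variation arguments of this kind also underlie [Zha] and [Kal].
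As in Hang and Yang [HY], we first solve a subcritical problem, whose
optimizers are centered automatically. The method needs $|z|^2$ to be
constant, as it is on a sphere, and on $D$ it is not. We get around
this in two ways. In case (A) we regard $D$ as a corner of a larger
matrix domain, and move the problem to the Shilov boundary of that
domain, where $|z|^2$ is constant. In case (B) we stay on $D$ and
estimate the commutator that multiplication by $|z|^2$ produces.

Section 2 describes the representations and states the conjecture.
Section 3 contains a sharp Sobolev inequality for holomorphic
functions and the norm estimate that follows from it. Section 4
contains the entropy bound. The commutator estimate needed there is
proved in Section 5.

\section{The Holomorphic Discrete Series and Its Coherent States}

The facts recalled in this section can be found in [Loo], [FK1] and
[FK2]. We realize $D$ as a convex circled domain in $V=\C^d$, on which
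$K$ acts linearly. Let $\theta$ be half the root multiplicity that is
usually denoted by $a$, and put $s=d/r$. Then $s\ge1+(r-1)\theta$ and
$g=s+1+(r-1)\theta$. The possibilities are as follows.
\begin{center}
\begin{tabular}{llcccc}
$G$ & $V$ & $r$ & $\theta$ & $s$ & $g$\\ \hline
$SU(r,n)$, $r\le n$ & $r\times n$ matrices & $r$ & $1$ & $n$ & $r+n$\\
$Sp(n,\R)$, $n\ge2$ & symmetric $n\times n$ & $n$ & $1/2$ & $(n+1)/2$ & $n+1$\\
$SO^*(2n)$, $n\ge4$ & skew $n\times n$ & $\lfloor n/2\rfloor$ & $2$ &
 $2\lceil n/2\rceil-1$ & $2n-2$\\
$SO_0(2,n)$, $n\ge5$ & $\C^n$ & $2$ & $n/2-1$ & $n/2$ & $n$\\
$E_{6(-14)}$ & $\C^{16}$ & $2$ & $3$ & $8$ & $12$\\
$E_{7(-25)}$ & $\C^{27}$ & $3$ & $4$ & $9$ & $18$
\end{tabular}
\end{center}

The space $V$ carries an inner product $(z|w)$ and a triple product
$\{z,w,v\}=L(z,w)v$, which is linear and symmetric in $z,v$ and
antilinear in $w$. All our inner products are linear in the first
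argument. The operators $L(z,w)$ belong to the complexified Lie
algebra of $K$, and
\[
L(z,w)^*=L(w,z),\qquad \tr L(z,w)=g\,(z|w).
\]
The vector fields $w-\frac12\{z,w,z\}$ generate one-parameter
subgroups of $G$. Every $z$ can be written as $\sum_{j=1}^rt_ju_j$
with singular values $t_j\ge0$, where the $u_j$ are orthonormal and
$\{u_i,u_j,u_k\}=2\delta_{ij}\delta_{jk}u_k$. The domain $D$ is given
by $\max t_j<1$, and its Shilov boundary by $t_1=\dots=t_r=1$. In
particular $|z|^2=r$ on the Shilov boundary.

Let $h(z,w)=1-(z|w)+\cdots$ be the polynomial in $z$ and $\bar w$ for
which $h(z,z)=\prod_j(1-t_j^2)$. It is $\det(1-zw^*)$ in the first two
rows of the table and $\det(1-zw^*)^{1/2}$ in the third. It has degree
$r$ in $z$ and no zeros on $\overline D\times D$. Hence
$h(tz,w)=\prod_{j=1}^r(1-t\lambda_j)$ with $|\lambda_j|<1$, and so
\begin{equation}\label{hbound}
|h(z,w)|\le2^r,\qquad|\arg h(z,w)|\le r\pi/2
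\qquad\text{on }\overline D\times D.
\end{equation}
Each $\gamma\in G$ is holomorphic near $\overline D$. With
$j_\gamma=(\det\gamma')^{1/g}$ one has
$h(\gamma z,\gamma w)=j_\gamma(z)h(z,w)\overline{j_\gamma(w)}$. For
the functions $k_a(z)=h(a,a)/|h(z,a)|^2$, $a\in D$, this gives
\begin{equation}\label{cocycle}
k_{\gamma0}(\gamma z)=|j_\gamma(z)|^{-2},\qquad
k_{\gamma b}(\gamma z)=k_b(z)\,k_{\gamma0}(\gamma z).
\end{equation}

The function $\varphi(z)=-\ln h(z,z)$ is the potential of an invariant
K\"ahler metric, with volume element $h(z,z)^{-g}dz$. We write
$|\cdot|_\varphi$ for the length of a covector in this metric, and
$\Delta=\sum\varphi^{i\bar k}\partial_i\bar\partial_k$ for the
Laplacian. Its coefficients are the entries of the Bergman operator,
and so are polynomials. One has
\begin{equation}\label{dphi}
\partial\varphi(v)=\Big(v\,\Big|\sum_j\frac{t_j}{1-t_j^2}\,u_j\Big),
\qquad|\partial\varphi|_\varphi^2=|z|^2,\qquad\Delta\varphi=d.
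\end{equation}

The holomorphic polynomials split into inequivalent irreducible
$K$-modules $\cP_\m$, indexed by the partitions
$\m=(m_1\ge\dots\ge m_r\ge0)$, and $\cP_0$ consists of the constants.
We write $f=\sum f_\m$ accordingly. In the Fischer inner product
$\langle\cdot,\cdot\rangle_F$, multiplication by $(z|w)$ is adjoint to
the derivative $\partial_w$. If $K_\m$ is the reproducing kernel of
$\cP_\m$ for this product, the Faraut--Kor\'anyi formula states that
for all $\alpha\in\C$
\begin{equation}\label{FK}
h(z,w)^{-\alpha}=\sum_\m(\alpha)_\m K_\m(z,w),\qquad
(\alpha)_\m=\prod_{j=1}^r\prod_{i=0}^{m_j-1}\big(\alpha-(j-1)\theta+i\big).
\end{equation}
Thus for $\nu>(r-1)\theta$ the function $h^{-\nu}$ is the reproducing
kernel of a Hilbert space $\cH_\nu$ of holomorphic functions on $D$,
with norm
\[
\|f\|_\nu^2=\sum_\m\|f_\m\|_F^2/(\nu)_\m .
\]
The operators $U_\gamma f=j_\gamma^\nu\cdot f\circ\gamma$ are unitary
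on $\cH_\nu$. The \emph{coherent states} are the unit vectors
$e_a=h(a,a)^{\nu/2}h(\cdot,a)^{-\nu}$, up to phase. Equivalently, they
are the vectors $U_\gamma1$, up to phase.

We call $\nu>(r-1)\theta$ \emph{admissible} if there is a probability
measure $\mu_\nu$ on $\overline D$ with
$\|f\|_\nu^2=\int|f|^2d\mu_\nu$ for all polynomials $f$. We then
identify $\cH_\nu$ with the closure of the polynomials in
$L^2(\mu_\nu)$. Products $f_1\bar f_2$ of polynomials span a dense
subspace of $C(\overline D)$. Hence $\mu_\nu$ is unique, and the
unitarity of $U_\gamma$ implies
\begin{equation}\label{quasi}
\int(\chi\circ\gamma)\,|j_\gamma|^{2\nu}\,d\mu_\nu=\int\chi\,d\mu_\nu .
\end{equation}
The weight $\nu=s$ is admissible, and $\mu_s$ is the $K$-invariant
measure on the Shilov boundary. Every $\nu>g-1$ is admissible, with
\[
d\mu_\nu=N_\nu\,h(z,z)^{\nu-g}dz,\qquad
N_\nu=\pi^{-d}\prod_{j=1}^r
\frac{\Gamma(\nu-(j-1)\theta)}{\Gamma(\nu-s-(j-1)\theta)} .
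\]

The weights $\nu>g-1$ make up the scalar holomorphic discrete series.
For a unit vector $f$ in such a space, the function
\[
\rho_f(z)=|\langle f,e_z\rangle_\nu|^2=|f(z)|^2h(z,z)^\nu
\]
is a probability density with respect to $N_\nu h(z,z)^{-g}dz$. It is
at most $1$, and it tends to zero at $\partial D$ because the
polynomials are dense. The Wehrl entropy is
\[
S(f)=-\int|f|^2\ln\rho_f\,d\mu_\nu\in[0,\infty].
\]
It is invariant under $U_\gamma$. Its value at the coherent states is
\[
S_\nu=\nu\,\frac{d}{d\nu}\ln N_\nu=\nu\sum_{j=1}^r
\Big(\frac{\Gamma'}{\Gamma}\big(\nu-(j-1)\theta\big)
-\frac{\Gamma'}{\Gamma}\big(\nu-s-(j-1)\theta\big)\Big).
\]
In this setting the Lieb--Wehrl conjecture takes the following form.

\begin{conjecture}\label{conj}
Let $\nu>g-1$. Then $S(f)\ge S_\nu$ for every unit vector
$f\in\cH_\nu$, with equality only if $f$ is a coherent state.
\end{conjecture}

\section{Sharp Norm Bounds}

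We first compute the second moment $\sum_i\|z_if\|_\nu^2$, where
$z_1,\dots,z_d$ are orthonormal coordinates, and show that every
density can be centered. These two tools are used throughout. We then
prove a sharp Sobolev inequality for weights $\nu\le s$, and transfer
it to the discrete series of a smaller domain.

For a sequence $T=(T_\m)$ we use the notation
\[
Tf=\sum_\m T_\m f_\m,\qquad T[f]=\sum_\m T_\m\|f_\m\|_\nu^2 .
\]

\subsection{Two Identities for the Second Moment}

Given $\m$, let $\m+\epsilon_j$ be obtained by adding $1$ to $m_j$,
and put
\[
c_j=m_j-(j-1)\theta,\qquad
\omega_j=\prod_{k\ne j}\frac{c_j-c_k+\theta}{c_j-c_k}.
\]
Then $\omega_j\ge0$, and $\omega_j=0$ exactly when $\m+\epsilon_j$ is
not a partition. Such indices $j$ are omitted from all sums below.

Let $\phi_\m(z)$ be the multiple of $K_\m(z,z)$ that equals $1$ on the
Shilov boundary. It is the normalized spherical (Jack) polynomial in
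$t_1^2,\dots,t_r^2$ [FK2, Ch.~XI], and it obeys the Pieri rule
$|z|^2\phi_\m=\sum_j\omega_j\phi_{\m+\epsilon_j}$ [Sta]. By Schur
orthogonality, the $K$-average of $|f|^2$ is
$\sum_\m\|f_\m\|_s^2\phi_\m$ for every polynomial $f$. Apply this to
$f\in\cP_\m$ and to the $z_if$, and use
$(\nu)_{\m+\epsilon_j}=(\nu+c_j)(\nu)_\m$. We find that the $V$-valued
polynomial $zf$ decomposes as
\begin{equation}\label{pieri}
zf=\sum_jv_j,\qquad v_j\in\cP_{\m+\epsilon_j}\otimes V,\qquad
\|v_j\|_\nu^2=\omega_j\,\frac{s+c_j}{\nu+c_j}\,\|f\|_\nu^2 .
\end{equation}
Schur's lemma now gives, for all $f\in\cH_\nu$, the known formula
(see [Upm])
\begin{equation}\label{B}
\sum_{i=1}^d\|z_if\|_\nu^2=B[f],\qquad
B_\m=\sum_j\omega_j\,\frac{s+c_j}{\nu+c_j}.
\end{equation}
We write $B'_\m=\partial B_\m/\partial\nu$, and define
\[
X_\m=\sum_j\frac{\omega_jc_j}{\nu+c_j},\qquad
Y_\m=\sum_j\frac{\omega_jc_j^2}{(\nu+c_j)^2},\qquad
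\Pi_\m=\prod_{j=1}^r\Big(1-\frac\theta{\nu+c_j}\Big).
\]
For fixed $\nu$, all of these sequences are bounded.

\begin{lemma}\label{moment}
Let $\nu>r\theta$. Then
\[
\nu B=d+(\nu-s)X,\qquad\nu(B+\nu B')=sX+(\nu-s)Y,\qquad
X_\m=\frac\nu\theta(\Pi_\m-\Pi_0).
\]
Moreover $X_0=0$ and $\inf_{\m\ne0}X_\m>0$.
\end{lemma}

\begin{proof}
Expansion in partial fractions gives
$1-\Pi_\m=\theta\sum_j\omega_j/(\nu+c_j)$. Letting $\nu\to\infty$ we
see that $\sum_j\omega_j=r$. Put $x_j=c_j/(\nu+c_j)$. The first two
identities follow from
\[
\nu\,\frac{s+c_j}{\nu+c_j}=s+(\nu-s)x_j,\qquad
\nu\,\frac{\partial x_j}{\partial\nu}=x_j^2-x_j .
\]
The third follows from $X_\m=r-\frac\nu\theta(1-\Pi_\m)$ and
$\Pi_0=1-r\theta/\nu$. Since $\nu>r\theta$, the $j$-th factor of
$\Pi_\m$ lies in $(0,1)$ and increases strictly with $m_j$. Hence
$X_\m\ge X_{(1,0,\dots,0)}>0$ for $\m\ne0$.
\end{proof}

The second identity plays the part that the Fisher information
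identity plays in [Car] and [Ban].

\begin{lemma}\label{green}
Let $\sigma$ be admissible. For every smooth function $\chi$ on $V$,
\begin{equation}\label{greeneq}
\int\Delta\chi\,d\mu_\sigma=\sigma\int(\sigma|z|^2-d)\,\chi\,d\mu_\sigma .
\end{equation}
The right side is nonnegative for every continuous plurisubharmonic
function $\chi$ on $V$.
\end{lemma}

\begin{proof}
By (\ref{dphi}),
$\Delta e^{-\sigma\varphi}=\sigma(\sigma|z|^2-d)e^{-\sigma\varphi}$.
For $\sigma>g+2$ the identity is therefore Green's formula. There are
no boundary terms, since $\Delta$ has polynomial coefficients and
$h^{\sigma-g}$ vanishes on $\partial D$ together with its gradient. If
$\chi$ is a polynomial in $z$ and $\bar z$, both sides are rational
functions of $\sigma$, by the formula for $\|\cdot\|_\sigma$. So they
agree for every admissible $\sigma$. Approximation in $C^2$ gives
(\ref{greeneq}) in general, and mollification gives the last
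assertion.
\end{proof}

\subsection{Centering}

Let $\sigma$ be admissible and let $F$ be a probability density with
respect to $\mu_\sigma$. We say that $F$, or any multiple of it, is
\emph{centered} if $\int zF\,d\mu_\sigma=0$. Define
\[
\Theta_F(a)=\int F\ln k_a\,d\mu_\sigma,\qquad a\in D.
\]

\begin{lemma}\label{center}
If $\Theta_F$ has a maximum at $0$, then $F$ is centered. For every
$F$ there is a $\gamma\in G$ such that
$F^\gamma=|j_\gamma|^{2\sigma}F\circ\gamma$ is centered.
\end{lemma}

\begin{proof}
The first assertion follows from the expansion
\begin{equation}\label{kexp}
k_a(z)=1+2\re(z|a)+O(|a|^2).
\end{equation}
By (\ref{cocycle}) and (\ref{quasi}),
$\Theta_{F^\gamma}(b)=\Theta_F(\gamma b)-\Theta_F(\gamma0)$. So it is
enough to show that $\Theta_F$ attains its maximum.

Take $a=\gamma0$ and $b=\gamma^{-1}0$ in (\ref{cocycle}). Then
$k_b(z)k_a(\gamma z)=1$, and $z=0$ gives $h(b,b)=h(a,a)$. With
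(\ref{hbound}) this shows that $k_a\le4^r/h(a,a)$ on $\overline D$.
Next, $\int\ln|h(z,a)|\,d\mu_\sigma(z)=0$ by the mean value property
on circles. With (\ref{hbound}) this shows that $\ln|h(\cdot,a)|$ is
bounded in $L^1(\mu_\sigma)$ uniformly in $a$.

Write $F=F_1+F_2$ with $F_1,F_2\ge0$, where $F_1$ is bounded and
$\int F_2\,d\mu_\sigma\le\frac14$. Using the $L^1$ bound for $F_1$ and
the pointwise bound for $F_2$, we get
$\Theta_F(a)\le(\frac34-\frac14)\ln h(a,a)+C$. This tends to $-\infty$
as $a\to\partial D$.
\end{proof}

\subsection{A Sharp Sobolev Inequality for Holomorphic Functions}

When $\nu<s$, the norm $\|\cdot\|_\nu$ is a fractional Sobolev norm on
the Shilov boundary. For related inequalities on the disk, see [Lli].

\begin{theorem}\label{sobolev}
Let $r\theta<\nu\le s$ and $p>1$. Suppose that $\sigma=p\nu$ is
admissible and $\sigma\ge s$. Then
\begin{equation}\label{sob}
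\int|f|^{2p}\,d\mu_\sigma\le\|f\|_\nu^{2p},\qquad f\in\cH_\nu ,
\end{equation}
with equality if and only if $f$ is a multiple of a coherent state.
\end{theorem}

\begin{proof}
\emph{Step 1: compactness.} For $0<t<1$ let $T_\alpha$ be the integral
operator with kernel $h(tz,w)^{-\alpha}$ with respect to $\mu_\sigma$.
If $\alpha=iy$, then by (\ref{hbound}) it maps $L^1$ to $L^\infty$
with norm at most $e^{r\pi|y|/2}$. By (\ref{FK}), $T_\alpha$ vanishes
on $\cH_\sigma^\perp$ and acts on $\cP_\m$ as the scalar
$t^{m_1+\dots+m_r}(\alpha)_\m/(\sigma)_\m$. Since
$\sigma-(r-1)\theta\ge1$, its norm on $L^2$ for $\alpha=\sigma+iy$ is
at most
\[
\prod_{l\ge1}(1+y^2/l^2)^{r/2}\le e^{r\pi|y|/2}.
\]
By Stein's interpolation theorem for analytic families [Ste], $T_\nu$
is bounded from $L^{(2p)'}$ to $L^{2p}$, uniformly in $t$. Now
$T_\nu=\Lambda\Lambda^*$, where $\Lambda f(z)=f(\sqrt t\,z)$ for
$f\in\cH_\nu$. Letting $t\to1$, we see that $\cH_\nu$ embeds
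continuously in $L^{2p}(\mu_\sigma)$. The embedding in
$L^2(\mu_\sigma)$ is compact, because $(\nu)_\m/(\sigma)_\m\to0$. So
the embedding in $L^{2q}(\mu_\sigma)$ is compact for $1<q<p$.

\emph{Step 2: the second variation.} For $1<q\le p$ let $\lambda_q$ be
the supremum of $\int|f|^{2q}d\mu_\sigma$ over unit vectors of
$\cH_\nu$. Suppose that it is attained at $f$ and that $|f|^{2q}$ is
centered. For $t\in\C$,
\[
\int|1+tz_i|^{2q}|f|^{2q}d\mu_\sigma\le\lambda_q\|f+tz_if\|_\nu^{2q},
\]
with equality at $t=0$. The terms of first order give
$\langle z_if,f\rangle_\nu=0$. Apply $\partial_t\bar\partial_t$ at
$t=0$ and sum over $i$. This gives the second inequality in
\begin{equation}\label{chain}
\frac{qd}{\sigma}\ \le\
\frac q{\lambda_q}\int|z|^2|f|^{2q}d\mu_\sigma\ \le\
B[f]=\frac d\nu-\frac{s-\nu}\nu\,X[f].
\end{equation}
The first inequality follows from Lemma \ref{green} on approximating
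$f$ by polynomials.

\emph{Step 3: the inequality.} Assume first that $\nu<s$. For $q<p$
there is a maximizer $f_q$, by Step 1. By (\ref{cocycle}) and
(\ref{quasi}),
\begin{equation}\label{subcrit}
\int|U_\gamma f|^{2q}d\mu_\sigma
=\int|f|^{2q}\,k_{\gamma0}^{\,\sigma-q\nu}\,d\mu_\sigma .
\end{equation}
For $f=f_q$ this is largest at $\gamma0=0$. Since $\sigma-q\nu\ne0$,
(\ref{kexp}) shows that $|f_q|^{2q}$ is centered. Hence
$(s-\nu)X[f_q]\le d(1-q/p)$, by (\ref{chain}). Choose the phase so
that $f_q(0)\ge0$. By Lemma \ref{moment}, $f_q\to1$ in $\cH_\nu$ as
$q\uparrow p$, and therefore also in $L^{2p}(\mu_\sigma)$. Thus
$\lambda_q\to1$, which proves (\ref{sob}). The case $\nu=s$ follows by
letting $\nu\uparrow s$, with $\sigma$ and a polynomial $f$ fixed.

\emph{Step 4: equality.} By (\ref{subcrit}) with $q=p$, both sides of
(\ref{sob}) are invariant under $U_\gamma$. So the coherent states
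give equality. Conversely, let $f$ be a unit vector that gives
equality. By Lemma \ref{center} we may assume that $|f|^{2p}$ is
centered, and we must show that $f$ is constant. With $q=p$,
(\ref{chain}) gives
\[
(s-\nu)X[f]=0,\qquad\int(\sigma|z|^2-d)|f|^{2p}d\mu_\sigma=0 .
\]
If $\nu<s$, the first relation suffices. If $\nu=s$, then $\sigma>s$,
and we use the second. Put $\chi_\delta=(|f|^{2p}+\delta)^{1/p}$. For
polynomial $f$, both $\chi_\delta$ and
$\delta^{1/p-1}|f|^{2p}-\chi_\delta$ are plurisubharmonic, the latter
being a convex increasing function of $|f|^{2p}$. By Lemma \ref{green}
and approximation,
\[
0\le\int(\sigma|z|^2-d)\chi_\delta\,d\mu_\sigma
\le\delta^{1/p-1}\int(\sigma|z|^2-d)|f|^{2p}d\mu_\sigma=0 .
\]
Letting $\delta\to0$ we get $\int(\sigma|z|^2-d)|f|^2d\mu_\sigma=0$.
By (\ref{B}) and Lemma \ref{moment}, applied with weight $\sigma$, the
function $f$ is constant.
\end{proof}

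\subsection{Passing to the Discrete Series}\label{cornersec}

The weights in Theorem \ref{sobolev} lie below the discrete series.
However, a weight in the discrete series of $D$ can satisfy its
hypotheses on a larger domain. Let $D\subset\widetilde D$ belong to the
same one of the three matrix families, the inclusion being given by
padding with zeros. Let $\pi:\widetilde D\to D$ take the upper left
corner. The determinant formula for $h$ gives
\[
\tilde h(Z,w)=h(\pi Z,w),\qquad Z\in\widetilde D,\quad w\in D.
\]
For $\nu>(\tilde r-1)\theta$ this has three consequences.
\begin{enumerate}
\item[(i)] The map $f\mapsto f\circ\pi$ takes reproducing kernels to
reproducing kernels. It is therefore an isometry of $\cH_\nu(D)$ into
$\cH_\nu(\widetilde D)$.
\item[(ii)] The function $f\circ\pi$ is coherent if and only if $f$
is. Indeed, $\tilde h(\cdot,Z)$ restricts to $h(\cdot,\pi Z)$ on $D$.
\item[(iii)] If $\nu$ is admissible for $\widetilde D$, then by (i) it
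is admissible for $D$, and $\mu_\nu=\pi_*\tilde\mu_\nu$.
\end{enumerate}
Property (iii) contains the classical fact that a corner of a random
unitary matrix has a weighted Bergman measure as its law; see [Ner].

\begin{corollary}\label{norm}
Let $G$ be $SU(r,n)$ or $Sp(n,\R)$, let $\nu>g-1$ be real, and let
$\bar\nu$ be the least element of $\theta\Z$ with $\bar\nu\ge\nu$. Let
$p>1$. Assume either that $p\nu\in\theta\Z$, or that
\[
p\nu>\bar\nu+r-1\ \ \text{for }SU(r,n),\qquad
p\nu>2\bar\nu-1\ \ \text{for }Sp(n,\R).
\]
Then every unit vector $f\in\cH_\nu$ satisfies
\[
N_{p\nu}\int_D\rho_f^{\,p}\,h(z,z)^{-g}dz=\int|f|^{2p}d\mu_{p\nu}\le1,
\]
with equality if and only if $f$ is a coherent state.
\end{corollary}

\begin{proof}
Let $\widetilde D$ consist of $r\times\bar\nu$ matrices, or of
symmetric matrices of size $2\bar\nu-1$, respectively. Then
$\tilde r\theta<\nu\le\tilde s=\bar\nu\le p\nu$. The weight $p\nu$ is
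admissible for $\widetilde D$. Under the first assumption this follows
from (iii), since $p\nu$ is the value of $s$ for a domain containing
$\widetilde D$. The second assumption says that $p\nu>\tilde g-1$. Now
apply Theorem \ref{sobolev} to $f\circ\pi$ and use (i)--(iii).
\end{proof}

\section{The Sharp Entropy Bound}

We rewrite Conjecture \ref{conj} as an entropy--energy inequality,
which makes sense for every admissible weight. We prove this
inequality on the Shilov boundary, and then prove the main theorem.

\subsection{An Entropy--Energy Functional}

Put $A_\m=\frac{\partial}{\partial\nu}\ln(\nu)_\m$. Then $A_0=0$,
$A_\m\ge0$, and $A_\m\to\infty$ as $m_1\to\infty$. For $f$ holomorphic
near $\overline D$,
\begin{equation}\label{Ader}
A[f]=-\frac{\partial}{\partial\nu}\|f\|_\nu^2 .
\end{equation}
Let $\cQ$ be the Hilbert space of those $f$ for which
$\|f\|_\nu^2+A[f]$ is finite. The polynomials are dense in $\cQ$, and
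$\cQ$ embeds compactly in $\cH_\nu$. For admissible $\nu$ and
$\|f\|_\nu=1$ we define
\[
J(f)=\nu A[f]-\int|f|^2\ln|f|^2\,d\mu_\nu .
\]

Suppose that $\nu>g-1$. Differentiate the integral formula for
$\|f_\m\|_\nu^2$ in $\nu$, and recall that the $f_\m$ are orthogonal
on every $K$-orbit. This gives
$\int\varphi|f|^2d\mu_\nu=A[f]+S_\nu/\nu$ for every unit vector
$f\in\cH_\nu$. Hence
\begin{equation}\label{SJ}
\cQ=\Big\{f\in\cH_\nu:\int\varphi|f|^2d\mu_\nu<\infty\Big\},\qquad
S(f)=S_\nu+J(f)\ \text{ on the unit sphere of }\cQ .
\end{equation}

In the rest of this subsection we assume:
\begin{enumerate}
\item[(H)] $\nu>r\theta$ is admissible, and $J$ is bounded below on
the polynomials of norm one.
\end{enumerate}
By (\ref{SJ}), this holds for all $\nu>g-1$. Under (H), the space
$\cQ$ embeds continuously in the Orlicz space on $\mu_\nu$ defined by
$\Phi(x)=x^2\ln(e+x)$. We have the pointwise bound
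\[
\big|v\bar f\ln|f|^2\big|\le C\big(1+\Phi(|f|)+\Phi(|v|)\big).
\]
By Vitali's theorem, $(v,f)\mapsto v\bar f\ln|f|^2$ is therefore
continuous from $\cQ\times\cQ$ to $L^1(\mu_\nu)$. The same bound
justifies first variations in any direction $v\in\cQ$. In particular,
$J$ is continuous in the norm of $\cQ$, and so is
\[
\cI(f)=\re\int\big(|z|^2f-Bf\big)\,\bar f\ln|f|^2\,d\mu_\nu .
\]
Let $P$ be the orthogonal projection of $L^2(\mu_\nu)$ onto $\cH_\nu$.
By (\ref{B}) we have $P(|z|^2f)=Bf$. Thus $|z|^2f-Bf$ is the
commutator of $|z|^2$ and $P$, applied to $f$.

\begin{lemma}\label{variation}
Assume {\rm(H)}.

{\rm(a)} The operators $U_\gamma$ preserve $\cQ$. For unit vectors
$f\in\cQ$,
\[
A[U_\gamma f]=A[f]-\Theta_{|f|^2}(\gamma0),\qquad J(U_\gamma f)=J(f).
\]

{\rm(b)} Let $\eps\ge0$. Suppose that $f$ minimizes $J+\eps A[\cdot]$
on the unit sphere of $\cQ$, with minimum $\lambda$, and that $|f|^2$
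is centered. Then
\begin{gather}
\lambda\re f(0)=-\re\int f\ln|f|^2\,d\mu_\nu,\label{testone}\\
\nu\,\cI(f)+sX[f]+(\nu-s)Y[f]\le C\eps,\label{stable}
\end{gather}
where $C=\nu\sup_\m|B'_\m|$.
\end{lemma}

Here and below, the unit sphere of $\cQ$ means the set of $f\in\cQ$
with $\|f\|_\nu=1$.

\begin{proof}
(a) For a polynomial $f$, differentiate
$\|j_\gamma^\nu f\circ\gamma\|_\nu^2=\|f\|_\nu^2$ in $\nu$. By
(\ref{Ader}), (\ref{cocycle}) and (\ref{quasi}),
\[
A[U_\gamma f]-A[f]=\int|U_\gamma f|^2\ln|j_\gamma|^2d\mu_\nu
=-\int|f|^2\ln k_{\gamma0}\,d\mu_\nu .
\]
Since $\ln k_{\gamma0}$ is bounded, this extends to $\cQ$. By
(\ref{quasi}), the integral $\int|f|^2\ln|f|^2d\mu_\nu$ changes by
$\nu$ times the same amount.

(b) The functional
\[
v\mapsto(\nu+\eps)A[v]-\int|v|^2\ln|v|^2d\mu_\nu
+\|v\|_\nu^2\ln\|v\|_\nu^2-\lambda\|v\|_\nu^2
\]
is nonnegative on $\cQ$ and vanishes at $f$. Its first variation in
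the direction $1$ gives (\ref{testone}). Its first variation in the
direction $Bf$ gives
\begin{equation}\label{EL}
(\nu+\eps)(AB)[f]-\re\int Bf\,\bar f\ln|f|^2d\mu_\nu-\lambda B[f]=0 .
\end{equation}
Differentiating (\ref{B}) in $\nu$ gives $\sum_iA[z_if]=(AB-B')[f]$,
first for polynomials and then on $\cQ$. In particular $z_if\in\cQ$.

Now take $v=(1+tz_i)f$ with $t\in\C$ small. Since $|f|^2$ is centered,
$\|v\|_\nu^2=1+|t|^2\|z_if\|_\nu^2$. The factor $1+tz_i$ is bounded
and bounded away from zero, so the functional is smooth in $t$, and
\[
\partial_t\bar\partial_t\big(|v|^2\ln|v|^2\big)\big|_{t=0}
=|z_if|^2\big(\ln|f|^2+2\big).
\]
Summing the second variations over $i$, we obtain
\[
(\nu+\eps)(AB-B')[f]-\int|z|^2|f|^2\ln|f|^2d\mu_\nu-B[f]-\lambda B[f]\ge0 .
\]
Subtracting (\ref{EL}) leaves $\cI(f)+B[f]+(\nu+\eps)B'[f]\le0$. By
Lemma \ref{moment} this implies (\ref{stable}).
\end{proof}

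\subsection{A Logarithmic Sobolev Inequality on the Shilov Boundary}

The next inequality is obtained by differentiating at an endpoint, as
Beckner [Bec] did on the sphere.

\begin{theorem}\label{lsi}
Suppose that $s>r\theta$, and take $\nu=s$. Every $f\in\cQ$ with
$\|f\|_s=1$ satisfies
\[
\int|f|^2\ln|f|^2\,d\mu_s\le s\,A[f],
\]
with equality if and only if $f$ is a coherent state.
\end{theorem}

\begin{proof}
Let $f$ be a polynomial with $\|f\|_s=1$. By Theorem \ref{sobolev}
with $\sigma=s$, the function
\[
\nu\mapsto\ln\|f\|_\nu^2-\frac\nu s\ln\int|f|^{2s/\nu}d\mu_s
\]
is nonnegative for $r\theta<\nu<s$. At $\nu=s$ it vanishes and has
derivative $-J(f)/s$. Hence $J(f)\ge0$. So (H) holds, and $J\ge0$ on
the unit sphere of $\cQ$ by continuity.

Since $J(1)=0$, the coherent states give equality, by Lemma
\ref{variation}(a). Conversely, suppose that $J(f)=0$. By Lemmas
\ref{center} and \ref{variation}(a) we may assume that $|f|^2$ is
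centered. On the Shilov boundary $|z|^2=r$, and $B_\m=r$ for all $\m$,
so $\cI(f)=0$. Now (\ref{stable}) with $\eps=0$ gives $X[f]\le0$, and
$f$ is constant by Lemma \ref{moment}.
\end{proof}

\subsection{The Minimum of the Wehrl Entropy}

A state of finite entropy need not belong to $\cQ$. The following
lemma shows that such states can be disregarded.

\begin{lemma}\label{reduce}
Let $\nu>g-1$. The infimum of $S$ over the unit sphere of $\cH_\nu$
equals its infimum over the unit sphere of $\cQ$, and every minimizer
belongs to $\cQ$.
\end{lemma}

\begin{proof}
Let $W\ge0$ be continuous on $D$. Suppose that $f$ minimizes
$S(f)+\int W|f|^2d\mu_\nu$ over the unit sphere of $\cH_\nu$, with
finite minimum $\lambda$. We claim that $f\in\cQ$.

For bounded holomorphic $\chi$, the variation
$(1+t\chi)f/\|(1+t\chi)f\|_\nu$ gives
\[
\int\re\chi\,\big(W-\ln\rho_f-\lambda\big)|f|^2d\mu_\nu=0 .
\]
The set $E=\{\rho_f\ge e^{-\lambda-1}\}$ is compact in $D$. The
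expression in parentheses is at least $1$ outside $E$, and at least
$-\lambda$ on $E$. So if $\re\chi\ge0$, then
\[
\int\re\chi\,|f|^2d\mu_\nu\le(\lambda+1)\max_E|\chi| .
\]
Take $\chi=h(\cdot,a)^{-1/(2r)}$ with $a\in D$. By (\ref{hbound}),
$|\chi|\le\sqrt2\re\chi$. Also, $\max_E|\chi|$ is bounded uniformly in
$a$. Hence $\|\chi^{1/2}f\|_\nu^2\le C$ with $C$ independent of $a$.
Pairing $\chi^{1/2}f$ with the unit vector $e_a$ gives
$\rho_f(a)\le C\,h(a,a)^{1/(2r)}$, that is,
\[
\varphi\le2r(\ln C-\ln\rho_f).
\]
Since $S(f)$ is finite, the claim follows from (\ref{SJ}).

The case $W=0$ is the second assertion of the lemma. For the first,
let $f_0$ be a unit vector of finite entropy and let $\delta>0$.
Choose $W$ tending to $\infty$ at $\partial D$, with
$\int W|f_0|^2d\mu_\nu\le\delta$. A minimizing sequence has a
subsequence that converges locally uniformly, and no mass escapes to
$\partial D$ because $W\to\infty$ there. By Fatou's lemma the limit
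$f$ is a minimizer. Then $f\in\cQ$ and $S(f)\le S(f_0)+\delta$.
\end{proof}

\begin{theorem}\label{main}
Let $\nu>g-1$, and assume one of the following:
\begin{enumerate}
\item[\rm(A)] $G=SU(r,n)$ and $\nu\in\Z$; or $G=Sp(n,\R)$ and
$\nu\in\frac12\Z$; or $G=SO^*(2n)$ and $\nu$ is an odd integer;
\item[\rm(B)] $\nu\ge g+\frac13(g-s)$.
\end{enumerate}
Then $S(f)\ge S_\nu$ for every unit vector $f\in\cH_\nu$, with
equality if and only if $f$ is a coherent state.
\end{theorem}

\begin{proof}
By Lemma \ref{reduce} and (\ref{SJ}), it suffices to show that
$J\ge0$ on the unit sphere of $\cQ$, with equality only at the
coherent states.

\emph{Case} (A). Let $\widetilde D$ be the domain of $r\times\nu$
matrices, of symmetric matrices of size $2\nu-1$, or of skew matrices
of size $\nu$, respectively. The table shows that
$D\subset\widetilde D$ and that $\tilde s=\nu>\tilde r\theta$.
Property (i) of Section \ref{cornersec} holds for all weights near
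$\nu$. By (\ref{Ader}), it follows that $A[f\circ\pi]=A[f]$, first for
polynomials and then on $\cQ$. By (iii), $\mu_\nu$ is the image of the
invariant measure on the Shilov boundary of $\widetilde D$. Hence
$J(f\circ\pi)=J(f)$. The result follows from Theorem \ref{lsi} on
$\widetilde D$, together with (ii).

\emph{Case} (B). The hypothesis says that $\nu>g$ and
\[
\kappa:=\frac{\nu-s}{\nu-g}\le4 .
\]
Define
\begin{equation}\label{Z}
Z_\m=\sum_j\frac{\omega_jc_j^2}{(\nu+c_j)(\nu+c_j+1)} .
\end{equation}
Then $Z_0=Y_0=0$, and $0\le Z_\m<Y_\m$ for $\m\ne0$. Put
\[
x=\nu X[f],\qquad y=(\nu-s)Y[f],\qquad y_*=(\nu-s)Z[f].
\]
Theorem \ref{comm}, proved in the next section, states that
$\nu\,\cI(f)\ge(\nu-s)X[f]-\sqrt{\kappa xy_*}$. So if $f$ is as in
Lemma \ref{variation}(b), then (\ref{stable}) gives
\begin{equation}\label{key}
x+y\ \le\ \sqrt{\kappa xy_*}+C\eps\ \le\
\frac{\sqrt\kappa}2\,(x+y_*)+C\eps .
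\end{equation}

Suppose first that $\kappa<4$, and let $\eps>0$. We have
$J=S-S_\nu$, where $S$ is nonnegative and, by Fatou's lemma, lower
semicontinuous on the unit sphere of $\cH_\nu$. Since $\cQ$ embeds
compactly in $\cH_\nu$, the functional $J+\eps A[\cdot]$ attains its
minimum $\lambda_\eps$ at some $f_\eps$, and we may take
$f_\eps(0)\ge0$. By Lemma \ref{variation}(a), $\Theta_{|f_\eps|^2}$
has its maximum at $0$, so $|f_\eps|^2$ is centered. Now (\ref{key})
gives $X[f_\eps]=O(\eps)$. Hence $f_\eps\to1$ in $L^2(\mu_\nu)$ as
$\eps\to0$, and (\ref{testone}) shows that $\lambda_\eps\to0$. For any
$f$ in the unit sphere of $\cQ$ we have
$J(f)+\eps A[f]\ge\lambda_\eps$, and so $J(f)\ge0$.

If $\kappa=4$, we obtain $J\ge0$ for polynomials by letting the weight
decrease to $\nu$, and then on $\cQ$ by continuity.

Finally, let $\kappa\le4$ and $J(f)=0$. By Lemmas \ref{center} and
\ref{variation}(a) we may assume that $|f|^2$ is centered. Then
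(\ref{key}) with $\eps=0$ gives $y\le y_*$. Since $Z_\m<Y_\m$ for
$\m\ne0$, the function $f$ is constant.
\end{proof}

The theorem extends to mixed states. Consider a density matrix with
eigenvalues $p_i>0$ and orthonormal eigenvectors $f_i$. By concavity,
the entropy of $\sum p_i\rho_{f_i}$ is at least
$\sum p_iS(f_i)\ge S_\nu$. Equality forces every $f_i$ to be coherent.
No two coherent states are orthogonal, so the state is then pure and
coherent.

\section{The Commutator Estimate}

In this section $\nu>g$. All norms and inner products are those of
$L^2(\mu_\nu)$, and $P^\perp=1-P$. With $Z$ as in (\ref{Z}), the
result is the following.

\begin{theorem}\label{comm}
For every $f\in\cQ$,
\[
\big|\nu\,\cI(f)-(\nu-s)X[f]\big|^2\ \le\
\frac{\nu-s}{\nu-g}\cdot\nu X[f]\cdot(\nu-s)Z[f].
\]
\end{theorem}

The proof has three parts.
\begin{enumerate}
\item We find a family of vector fields along which integration by
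parts has polynomial coefficients. One of them, $\xi$, turns the
quantity to be estimated into the inner product of $P^\perp\xi f$ with
$f\ln|f|^2$.
\item We bound $\|P^\perp\xi f\|$. The point is that the pieces $v_j$
in (\ref{pieri}) make mutually orthogonal contributions, whose norms
can be computed exactly.
\item We bound the distance from $f\ln|f|^2$ to the holomorphic
functions by H\"ormander's estimate for $\bar\partial$.
\end{enumerate}

Let $M=M(z)=1-\frac12L(z,z)$. This operator on $V$ is self-adjoint,
and $Mu_j=(1-t_j^2)u_j$. So (\ref{dphi}) gives
\begin{equation}\label{Mphi}
\partial\varphi(Mv)=(v|z),\qquad v\in V.
\end{equation}
For a holomorphic polynomial map $v:V\to V$, define another such map
$Rv$ by
\[
(Rv(z)|w)=\Big(\nu-\frac g2\Big)(v(z)|w)+\frac12\tr\big(v'(z)L(z,w)\big),
\qquad w\in V.
\]
We write $\dv v=\sum_i\partial v^i/\partial z_i$, where the $v^i$ are
the coordinates of $v$.

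\begin{lemma}\label{parts}
For every such $v$ we have $P^\perp(Rv|z)=(Rv|z)-\dv v$, and
\begin{equation}\label{ibp}
\int\partial\chi(Mv)\,d\mu_\nu=\int\chi\,P^\perp(Rv|z)\,d\mu_\nu,
\qquad\chi\in C^1(V).
\end{equation}
If $f\in\cP_\m$ and $zf=\sum v_j$ as in {\rm(\ref{pieri})}, then
$Rv_j=(\nu+c_j)v_j$.
\end{lemma}

\begin{proof}
Since $\tr L(v,z)=g(v|z)$, we have
\[
\dv(Mv)=\dv v-\frac g2(v|z)-\frac12\tr\big(v'L(z,z)\big).
\]
With (\ref{Mphi}) this gives
\[
-\dv\big(h^{\nu-g}Mv\big)=\big((Rv|z)-\dv v\big)\,h^{\nu-g},
\qquad h=h(z,z).
\]
The domain $D$ is convex and $h^{\nu-g}$ vanishes on its boundary. We
may therefore integrate by parts against $\chi$. When $\bar\chi$ is a
holomorphic polynomial, the result says that $(Rv|z)-\dv v$ is
orthogonal to $\bar\chi$. As $\dv v$ is holomorphic, the first two
assertions follow.

If $(b_i)$ is the coordinate basis of $V$, then
$\tr(v'L(z,w))=\sum_i\partial v^i\big(L(b_i,w)z\big)$. The operators
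$L(b_i,w)$ lie in the complexified Lie algebra of $K$, so $R$
preserves each space $\cP_{\mathbf n}\otimes V$. For $v=zf$ the
definition of $R$ gives
\begin{equation}\label{raise}
(R(zf)|w)=E_wf:=\nu(z|w)f+\tfrac12\,\partial f\big(\{z,w,z\}\big).
\end{equation}
The operator $\partial_w-E_w$ generates $U_\gamma$ along the flow of
$w-\frac12\{z,w,z\}$, and so it is skew-symmetric on polynomials.
Using this for both $w$ and $iw$, we see that $E_w$ is adjoint to
$\partial_w$. Hence, for $q\in\cP_{\m+\epsilon_j}$,
\[
\langle E_wf,q\rangle=\langle f,\partial_wq\rangle
=\frac{\langle(z|w)f,q\rangle_F}{(\nu)_\m}
=(\nu+c_j)\langle(z|w)f,q\rangle .
\]
This is the last assertion.
\end{proof}

Define $\xi\chi=\partial\chi(Mz)$. Since $Rz=\nu z$ and $\dv z=d$, the
case $v=z$ of (\ref{ibp}) reads
\begin{equation}\label{xi}
\int\xi\chi\,d\mu_\nu=\int(\nu|z|^2-d)\,\chi\,d\mu_\nu .
\end{equation}

\begin{lemma}\label{hankel}
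For every holomorphic polynomial $f$,
\[
P\xi f=(\nu B-d)f,\qquad\|P^\perp\xi f\|^2\le(\nu-s)Z[f].
\]
\end{lemma}

\begin{proof}
The first identity is (\ref{xi}) with $\chi=f\bar q$, where $q$ is a
holomorphic polynomial. The operator $P^\perp\xi$ commutes with $K$.
So by Schur's lemma it suffices to prove the inequality for
$f\in\cP_\m$.

Put $\eta_j=P^\perp(v_j|z)$. By (\ref{raise}) and Lemma \ref{parts},
\[
\xi f=\partial f(z)-\tfrac12\,\partial f\big(\{z,z,z\}\big)
=\partial f(z)-\sum_jc_j(v_j|z).
\]
Here $\partial f(z)=\sum_iz_i\partial_if$ is holomorphic, and
therefore $P^\perp\xi f=-\sum_jc_j\eta_j$.

Apply (\ref{ibp}) with $v=v_j$ and $\chi=(z|v_k)$. Since
$\partial\chi=(\,\cdot\,|v_k)$, we get
\[
\int(Mv_j|v_k)\,d\mu_\nu=(\nu+c_j)\langle\eta_j,\eta_k\rangle .
\]
As $M$ is self-adjoint, interchanging $j$ and $k$ shows that the left
side also equals $(\nu+c_k)\langle\eta_j,\eta_k\rangle$. The $c_j$ are
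distinct, so the $\eta_j$ are mutually orthogonal.

Their sum is $P^\perp(|z|^2f)=(|z|^2-B_\m)f$. Hence
\[
\|\eta_j\|^2=\big\langle(v_j|z),(|z|^2-B_\m)f\big\rangle
=\int(|z|^2-B_\m)(v_j|zf)\,d\mu_\nu
=(B_{\m+\epsilon_j}-B_\m)\|v_j\|^2 .
\]
By Lemma \ref{moment}, and because the factors of $\Pi_\m$ lie in
$(0,1)$,
\[
B_{\m+\epsilon_j}-B_\m=\frac{\nu-s}\theta\big(\Pi_{\m+\epsilon_j}-\Pi_\m\big)
\le\frac{\nu-s}{(\nu+c_j)(\nu+c_j+1)} .
\]
Also $\|v_j\|^2\le\omega_j\|f\|^2$, by (\ref{pieri}). Thus
$\|P^\perp\xi f\|^2=\sum_jc_j^2\|\eta_j\|^2\le(\nu-s)Z_\m\|f\|^2$.
\end{proof}

We use H\"ormander's estimate in the following form [Hor], [Dem]. Let
$\psi$ be smooth and strictly plurisubharmonic on a bounded
pseudoconvex domain, and let $F\in L^2(e^{-\psi}dz)$ be smooth. Then
the squared distance in $L^2(e^{-\psi}dz)$ from $F$ to the holomorphic
functions is at most $\int|\bar\partial F|_\psi^2\,e^{-\psi}dz$, the
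length being taken in the K\"ahler metric with potential $\psi$. With
$\psi=(\nu-g)\varphi$ this reads
\begin{equation}\label{hor}
\|P^\perp F\|^2\le\frac1{\nu-g}\int|\bar\partial F|_\varphi^2\,d\mu_\nu .
\end{equation}

\begin{proof}[Proof of Theorem \ref{comm}]
Both sides are continuous on $\cQ$, so we may assume that $f$ is a
polynomial. Put $F_\delta=f\ln(|f|^2+\delta)$ for $\delta>0$. By
(\ref{xi}) with $\chi=f\overline{F_\delta}$,
\[
\big\langle(\nu|z|^2-d)f,F_\delta\big\rangle=\langle\xi f,F_\delta\rangle
+\int\frac{|f|^2}{|f|^2+\delta}\,\bar f\,\xi f\,d\mu_\nu .
\]
Subtract $\langle(\nu B-d)f,F_\delta\rangle=\langle P\xi f,F_\delta\rangle$
and let $\delta\to0$. The last integral tends to
$\langle\xi f,f\rangle$, which equals $(\nu-s)X[f]$ by Lemmas
\ref{hankel} and \ref{moment}. We obtain
\begin{equation}\label{final}
\nu\,\cI(f)-(\nu-s)X[f]
=\lim_{\delta\to0}\re\langle P^\perp\xi f,P^\perp F_\delta\rangle .
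\end{equation}

Now $\bar\partial F_\delta=f^2\,\overline{\partial f}/(|f|^2+\delta)$,
so that
$|\bar\partial F_\delta|_\varphi^2\le|\partial f|_\varphi^2=\Delta|f|^2$.
By (\ref{hor}) and Lemmas \ref{green} and \ref{moment},
\[
\|P^\perp F_\delta\|^2\le\frac1{\nu-g}\int\Delta|f|^2\,d\mu_\nu
=\frac{\nu-s}{\nu-g}\cdot\nu X[f].
\]
The theorem follows from (\ref{final}), Lemma \ref{hankel} and the
Cauchy--Schwarz inequality.
\end{proof}

This completes the proof of Theorem \ref{main}. The threshold in (B)
comes from the factor $1/(\nu-g)$ in (\ref{hor}), and we have no
reason to think that Conjecture \ref{conj} fails below it.

\begin{center}{\large\bf References}\end{center}
\begin{list}{}{\setlength{\leftmargin}{3.6em}\setlength{\labelwidth}{3em}
\setlength{\itemsep}{0pt}}\small
\item[{[Ban]}] Bandyopadhyay, J.: Optimal concentration for $SU(1,1)$
coherent state transforms and an analogue of the Lieb--Wehrl
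conjecture for $SU(1,1)$, Comm. Math. Phys. 285, 1065--1086, 2009
\item[{[Bec]}] Beckner, W.: Sobolev inequalities, the Poisson
semigroup, and analysis on the sphere $S^n$, Proc. Nat. Acad. Sci. USA
89, 4816--4819, 1992
\item[{[Car]}] Carlen, E.A.: Some integral identities and inequalities
for entire functions and their application to the coherent state
transform, J. Funct. Anal. 97, 231--249, 1991
\item[{[Dem]}] Demailly, J.-P.: Estimations $L^2$ pour l'op\'erateur
$\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif
au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci.
\'Ecole Norm. Sup. 15, 457--511, 1982
\item[{[FK1]}] Faraut, J. and Kor\'anyi, A.: Function spaces and
reproducing kernels on bounded symmetric domains, J. Funct. Anal. 88,
64--89, 1990
\item[{[FK2]}] Faraut, J. and Kor\'anyi, A.: Analysis on Symmetric
Cones, Oxford University Press, 1994
\item[{[Fra]}] Frank, R.L.: Sharp inequalities for coherent states and
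their optimizers, arXiv:2210.14798
\item[{[FL]}] Frank, R.L. and Lieb, E.H.: Sharp constants in several
inequalities on the Heisenberg group, Ann. of Math. 176, 349--381, 2012
\item[{[HZ]}] van Haastrecht, R. and Zhang, G.: Wehrl inequalities for
matrix coefficients of holomorphic discrete series, arXiv:2412.18382
\item[{[HY]}] Hang, F. and Yang, P.: A simpler proof of Frank and
Lieb's sharp inequality on the Heisenberg group, preprint, 2022
\item[{[Hor]}] H\"ormander, L.: $L^2$ estimates and existence theorems
for the $\bar\partial$ operator, Acta Math. 113, 89--152, 1965
\item[{[Kal]}] Kalaj, D.: The Gromov--Ros conjecture for rank-one
symmetric spaces of noncompact type, arXiv:2607.20055
\item[{[Kul]}] Kulikov, A.: Functionals with extrema at reproducing
kernels, Geom. Funct. Anal. 32, 938--949, 2022
\item[{[Lie]}] Lieb, E.H.: Proof of an entropy conjecture of Wehrl,
Comm. Math. Phys. 62, 35--41, 1978
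\item[{[LS1]}] Lieb, E.H. and Solovej, J.P.: Proof of an entropy
conjecture for Bloch coherent spin states and its generalizations,
Acta Math. 212, 379--398, 2014
\item[{[LS2]}] Lieb, E.H. and Solovej, J.P.: Proof of the Wehrl-type
entropy conjecture for symmetric $SU(N)$ coherent states, Comm. Math.
Phys. 348, 567--578, 2016
\item[{[LS3]}] Lieb, E.H. and Solovej, J.P.: Wehrl-type coherent state
entropy inequalities for $SU(1,1)$ and its $AX+B$ subgroup, in:
Partial Differential Equations, Spectral Theory, and Mathematical
Physics, EMS Press, 301--314, 2021
\item[{[Lli]}] Llinares, A.: Contractive inequalities between
Dirichlet and Hardy spaces, Rev. Mat. Iberoam. 40, 2024
\item[{[Loo]}] Loos, O.: Bounded Symmetric Domains and Jordan Pairs,
University of California, Irvine, 1977
\item[{[Ner]}] Neretin, Yu.A.: Hua-type integrals over unitary groups
and over projective limits of unitary groups, Duke Math. J. 114,
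239--266, 2002
\item[{[Sin]}] Singh, M.: On the Lieb--Wehrl entropy conjecture for
$SU(N,1)$, arXiv:2501.10061
\item[{[Sta]}] Stanley, R.P.: Some combinatorial properties of Jack
symmetric functions, Adv. Math. 77, 76--115, 1989
\item[{[Ste]}] Stein, E.M.: Interpolation of linear operators, Trans.
Amer. Math. Soc. 83, 482--492, 1956
\item[{[Upm]}] Upmeier, H.: Eigenvalues of $K$-invariant Toeplitz
operators on bounded symmetric domains, Integral Equations Operator
Theory 93, 2021
\item[{[Weh]}] Wehrl, A.: On the relation between classical and
quantum-mechanical entropy, Rep. Math. Phys. 16, 353--358, 1979
\item[{[Zha]}] Zhang, H.: Wehrl-type entropy problem for compact
connected semisimple Lie groups, arXiv:2609.18919
\end{list}

\end{document}
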